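\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{Conformal bisection of curvilinear angles and the Brjuno condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a germ of holomorphic diffeomorphism of $(\C,0)$ with an indifferent fixed point is linearizable as soon as one twisted cohomological equation over it can be solved for every right hand side. No arithmetic assumption is made.

We apply this to Kasner's problem of bisecting the angle between two real analytic arcs by a Schwarz reflection. Every angle of magnitude $\theta$ can be bisected if and only if $\theta/\pi$ is a Brjuno number, and the same holds for the division into $k$ equal parts. For any other magnitude, the angle between a line and almost any member of an explicit family of rational cubics cannot be divided at all. In the Brjuno case, we show that the Brjuno sum gives the size of the bisector up to a lower order term.
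\end{abstract}

\section{Introduction}

This article is concerned with curvilinear angles, that is, pairs of germs of real analytic arcs through the origin of $\C$. Each such arc carries a Schwarz reflection. A \emph{bisector} of an angle is a third analytic arc whose reflection exchanges the two sides. We determine the magnitudes $\theta$ for which every angle has a bisector and, more generally, can be divided into $k$ equal parts.

The problem goes back to the work of E.~Kasner on conformal geometry \cite{Kas13}; see \cite{Kos22} for a recent account and \cite{CL01} for a continuous version. When $\theta/\pi$ is irrational, a formal bisector always exists and only its convergence is in question. G.~A.~Pfeiffer \cite{Pfe17,Pfe18} showed that the series which straighten or bisect an angle may diverge if $\theta/\pi$ is extremely well approximated by rationals. Rational and tangential angles lead to parabolic germs; we refer to I.~Nakai \cite{Nak98}, J.-M.~Tr\'epreau \cite{Tre03}, and P.~Ahern and X.~Gong \cite{AG05} for their study. In the positive direction, A.~D.~Brjuno's theorem \cite{Brj71} shows that the angle can be straightened, hence bisected, when $\alpha=\theta/\pi$ is a \emph{Brjuno number}. This means that $\alpha$ is irrational and that the denominators $q_n$ of its convergents satisfy
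$$
B(\alpha):=\sum_{n\geq 0}\frac{\log q_{n+1}}{q_n}<+\infty .
$$
J.-C.~Yoccoz \cite{Yoc95} proved that this condition is optimal for the linearization of germs. His theorem gives optimality in other conjugacy problems too, recently for hyperbolic Bishop surfaces \cite{Che26}.

Bisection asks for much less than a linearization. It asks for one iterative square root, and many non-linearizable germs have one. Its small divisors are the numbers $1+e^{im\theta}$, and these may be larger than $1/(3m)$ in modulus while $\theta/\pi$ is not a Brjuno number (Example \ref{ex:divisors}). We show that Brjuno's condition is nevertheless necessary, for every $k\geq2$ (Theorem \ref{th:main}). When it fails, almost every member of a fixed family of rational cubics gives a counterexample (Theorem \ref{th:cubics}). When it holds, the reflections in the bisectors of a bounded part of this family are injective on a common disc, whose largest radius is $\exp(-B+O(\sqrt B))$ with $B=B(\theta/\pi)$ (Theorem \ref{th:size}). To our knowledge, these results are new. For germs that are subject to no reality or algebraicity constraint, centralizers can be controlled through the renormalization constructions of Yoccoz and R.~P\'erez-Marco \cite{Yoc95,PM95}, and we do not claim the mere existence of such germs without iterative roots.

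The proofs rest on a linearization criterion, which is the subject of Section \ref{sec:dyn}. If the equation $u\circ f-au=v$ can be solved for all $v$, then an orbit of $f$ that starts and ends very near the origin cannot travel far in between. An area estimate shows that an indifferent germ with this property is linearizable. In Section \ref{sec:angles}, we obtain such an equation by differentiating the iterative root with respect to the arc. We do so at a complex value of the parameters, for which the germ is a quadratic polynomial. The passage from real to complex parameters uses the potential theoretic argument of Yu.~S.~Ilyashenko \cite{Ily79} and P\'erez-Marco \cite{PM01}.

\section{Indifferent germs of $(\C,0)$ and their twisted cohomological equations}\label{sec:dyn}

Let $\cO$ be the ring of germs of holomorphic functions at $0\in\C$. We write $D_r=\{|z|<r\}$ and $\|u\|_r=\sup_{D_r}|u|$. The $N$-th iterate of a germ of diffeomorphism $f$ of $(\C,0)$ is denoted by $f^N$, and $f'(0)$ is its multiplier.

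\begin{definition}
The germ $f$ is {\bf indifferent} if $|f'(0)|=1$. It is {\bf linearizable} if it is holomorphically conjugate to $z\mapsto f'(0)z$. For a unit $a\in\cO$, we define
$$
L_{f,a}:\cO\to\cO,\qquad L_{f,a}u=u\circ f-a\,u .
$$
\end{definition}

We shall use the following known results, in which $\alpha\in\R$, $\lambda=e^{2\pi i\alpha}$, and $C_0$ is an absolute constant.
\begin{itemize}
\item[(A)] Let $\alpha$ be a Brjuno number, and let $f=\lambda z+O(z^2)$ be holomorphic and injective on $D_1$. Then $f$ is conjugate to the rotation of a disc on a domain containing $D_r$, where $\log r=-B(\alpha)-C_0$ \cite{Brj71,Yoc95}.
\item[(B)] If $\alpha$ is not a Brjuno number, then $\lambda z+z^2$ is not linearizable \cite{Yoc95}. For rational $\alpha$, this is because no iterate is the identity.
\item[(C)] If $\alpha$ is a Brjuno number, then the conformal radius $\rho$ of the Siegel disc of $\lambda z+z^2$ satisfies $|\log\rho+B(\alpha)|\leq C_0$ \cite{Yoc95,BC04}.
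\end{itemize}

\begin{theorem}\label{th:criterion}
Let $f$ be an indifferent germ and let $a\in\cO$ be a unit. If $L_{f,a}$ is onto, then $f$ is linearizable. The converse holds if $|a(0)|\neq1$.
\end{theorem}

\begin{remark}
The divisors of the equation $L_{f,a}u=v$ are the numbers $f'(0)^m-a(0)$. They are bounded away from zero when $|a(0)|\neq1$. The obstruction therefore comes from the dynamics of $f$.
\end{remark}

One consequence is that the Brjuno condition on the tangential eigenvalue cannot be weakened in J.~P\"oschel's theorem on invariant curves \cite{Pos86}.

\begin{corollary}
Let $\lambda=e^{2\pi i\alpha}$, where $\alpha\in\R$ is not a Brjuno number, and let $\nu\in\C\setminus\{0,1,\lambda\}$. There is a germ of diffeomorphism of $(\C^2,0)$ with linear part $\mathrm{diag}(\lambda,\nu)$ that has no smooth holomorphic invariant curve tangent to the first axis.
\end{corollary}

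\begin{proof}
Let $f=\lambda z+z^2$. By (B) and the theorem, some $v\in\cO$ is not in the range of $L_{f,\nu}$. This operator is invertible on $1$-jets, so we may take $v=O(z^2)$. A graph $w=u(z)$ is invariant under $(z,w)\mapsto(f(z),\nu w+v(z))$ only if $L_{f,\nu}u=v$.
\end{proof}

We shall deduce Theorem \ref{th:criterion} from a quantitative statement, which is also needed in Section \ref{sec:angles}.

\begin{proposition}\label{prop:key}
Let $f$ be an indifferent germ that is holomorphic and injective near $\overline{D_R}$. Let $a$ and $e$ be holomorphic and nowhere zero near $\overline{D_R}$. Let $u_m$, $m\geq3$, be holomorphic functions on a disc containing $\overline{D_R}\cup f(\overline{D_R})$ such that
\begin{equation}\label{eq:um}
u_m(f(z))-a(z)u_m(z)=e(z)z^m
\end{equation}
on $\overline{D_R}$. Assume that, for some $0<\delta\leq R/2$,
\begin{equation}\label{eq:decay}
\|u_m\|_\delta=O\big((R/2)^m\big)\quad\text{as } m\to\infty .
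\end{equation}
Then every iterate $f^N$, $N\geq1$, is defined on $D_{\delta/30}$ and maps it into $D_\delta$. In particular, $f$ is linearizable.
\end{proposition}

The proof uses two lemmas. In the first one we sum the equation along an orbit, as is usual for cohomological equations (see \cite{Liv72}).

\begin{lemma}\label{lem:orbit}
Under the assumptions of Proposition \ref{prop:key}, let $x_0,\ldots,x_N$ be points of $\overline{D_R}$ with $x_{j+1}=f(x_j)$. If $x_0$ and $x_N$ belong to $D_\delta$, then $|x_j|\leq R/2$ for all $j$.
\end{lemma}

\begin{proof}
We may assume that $x_0,\ldots,x_{N-1}$ are distinct. Indeed, if they are not, then $x_0$ is periodic since $f$ is injective, and we replace $N$ by its period.

Set $A_0=1$ and $A_{j+1}=a(x_j)A_j$. We evaluate (\ref{eq:um}) at $x_j$, divide by $A_{j+1}$ and sum over $j$. This gives
$$
\frac{u_m(x_N)}{A_N}-u_m(x_0)=\sum_{j=0}^{N-1}c_jx_j^m,\qquad c_j:=\frac{e(x_j)}{A_{j+1}}\neq0 .
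$$
By (\ref{eq:decay}), the left hand side is $O((R/2)^m)$. Hence the series
$$
\sum_{m\geq3}t^m\sum_{j=0}^{N-1}c_jx_j^m=\sum_{j=0}^{N-1}c_j\frac{(x_jt)^3}{1-x_jt}
$$
converges for $|t|<2/R$. Since the $x_j$ are distinct, the right hand side has a pole at $1/x_j$ whenever $x_j\neq0$. Thus $|x_j|\leq R/2$.
\end{proof}

The second lemma follows from the classical estimate of the logarithmic area of a univalent map (see \cite{Pom75} for this method).

\begin{lemma}\label{lem:area}
Let $\varphi_1,\varphi_2:D_1\to D_1$ be injective holomorphic maps fixing $0$, with $|\varphi_1'(0)|=|\varphi_2'(0)|$. Assume that $\max(|\varphi_1(z)|,|\varphi_2(z)|)\to1$ as $|z|\to1$. Then $|\varphi_1'(0)|\geq\exp(-2)$.
\end{lemma}

\begin{proof}
Let $\ell=-\log|\varphi_1'(0)|\geq0$. Fix $i\in\{1,2\}$ and write $\log(\varphi_i(z)/z)=\sum_{n\geq0}c_nz^n$, so that $\mathrm{Re}\,c_0=-\ell$. For $0<r<t<1$, the map $\varphi_i$ sends the annulus $\{r<|z|<t\}$ injectively into $\{m(r)<|w|<1\}$, where $m(r)=\min_{|z|=r}|\varphi_i|$. Comparing areas in the metric $|dw|/|w|$, we get
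$$
2\pi\log\frac tr+\pi\sum_{n\geq1}n|c_n|^2(t^{2n}-r^{2n})=\iint_{r<|z|<t}\left|\frac{\varphi_i'}{\varphi_i}\right|^2\leq2\pi\log\frac1{m(r)} .
$$
As $r\to0$, we have $\log(r/m(r))\to\ell$. Letting $r\to0$ and then $t\to1$, we find $\sum_{n\geq1}n|c_n|^2\leq2\ell$. Therefore the function
$$
h_i(z):=\log|\varphi_i(z)/z|+\ell=\mathrm{Re}\sum_{n\geq1}c_nz^n
$$
has mean square at most $\frac12\sum_{n\geq1}|c_n|^2\leq\ell$ on every circle $|z|=t$.

By assumption, $\max(h_1,h_2)$ tends uniformly to $\ell$ as $|z|\to1$. Averaging the inequality $\max(h_1,h_2)^2\leq h_1^2+h_2^2$ over $|z|=t$ and letting $t\to1$, we obtain $\ell^2\leq2\ell$. Hence $\ell\leq2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $N\geq1$. Consider the open set
$$
W=\{x\in D_\delta\;:\;f^j(x)\in D_R\text{ for }0<j<N,\ f^N(x)\in D_\delta\},
$$
and let $U$ be its connected component containing $0$. If a Jordan curve lies in $W$, so does its interior, by the maximum principle applied successively to $f,f^2,\ldots,f^N$. Hence $U$ is simply connected.

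By Lemma \ref{lem:orbit}, we have $f^j(U)\subset\overline{D_{R/2}}$ for $0\leq j\leq N$. So these iterates are defined and continuous on $\overline U$, with values in $\overline{D_{R/2}}$. A point of $\partial U$ does not belong to $W$, although its intermediate iterates lie in $D_R$. Consequently,
$$
\max\big(|x|,|f^N(x)|\big)=\delta\quad\text{for all }x\in\partial U .
$$
Let $\varphi:D_1\to U$ be a Riemann map with $\varphi(0)=0$. The map $f^N$ is injective on $U$ and $|(f^N)'(0)|=1$. Thus Lemma \ref{lem:area} applies to $\varphi/\delta$ and $(f^N\circ\varphi)/\delta$, and gives $|\varphi'(0)|\geq\delta\exp(-2)$. Since $4\exp(2)<30$, Koebe's one-quarter theorem shows that $U$ contains $D_{\delta/30}$. This proves the first assertion.

Let $\lambda=f'(0)$. The averages $H_N=\frac1N\sum_{j<N}\lambda^{-j}f^j$ are bounded by $\delta$ on $D_{\delta/30}$. They satisfy $H_N'(0)=1$ and, near the origin,
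$$
H_N\circ f-\lambda H_N=\frac\lambda N\big(\lambda^{-N}f^N-\mathrm{id}\big).
$$
Any limit of a subsequence of $(H_N)$ therefore linearizes $f$.
\end{proof}

\begin{corollary}\label{cor:germs}
Let $f$ be an indifferent germ, let $a,e\in\cO$ be units, and let $u_m\in\cO$, $m\geq3$, satisfy (\ref{eq:um}) as germs. Assume that, for every $r>0$, there is $\delta>0$ such that all the $u_m$ are holomorphic on $D_\delta$ and $\|u_m\|_\delta=O(r^m)$. Then $f$ is linearizable.
\end{corollary}

\begin{proof}
The assumption for $r=1$ provides a disc on which all the $u_m$ are holomorphic. For $R$ small enough, all the hypotheses of Proposition \ref{prop:key} that precede (\ref{eq:decay}) are then satisfied. The assumption for $r=R/2$ gives (\ref{eq:decay}), and we may decrease $\delta$ so that $\delta\leq R/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:criterion}]
Assume that $L=L_{f,a}$ is onto. It induces a surjective, hence bijective, linear map on each space of $n$-jets. Thus $L$ is bijective, and the $n$-th Taylor coefficient $(L^{-1}v)_n$ is a linear function of the $n$-jet of $v$.

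Fix $r>0$. The Banach space of bounded holomorphic functions on $D_r$ is the union of the closed, convex and symmetric sets
$$
\{v\;:\;|(L^{-1}v)_n|\leq j^{n+1}\text{ for all }n\geq0\},\qquad j=1,2,\ldots
$$
By Baire's theorem, one of them contains a ball centered at $0$. Hence there are $\delta,C>0$ such that $\|L^{-1}v\|_\delta\leq C\|v\|_r$ for all $v$ in this space. Corollary \ref{cor:germs} now applies to $u_m=L^{-1}(z^m)$ and $e=1$.

For the converse, we may assume that $f(z)=\lambda z$. If $|a(0)|>1$, we write the equation as $u=(u\circ f-v)/a$. If $|a(0)|<1$, we write it as $u=(au+v)\circ f^{-1}$. In both cases, the right hand side is a contraction for the norm $\|\cdot\|_r$ when $r$ is small.
\end{proof}

\section{Curvilinear angles in $(\C,0)$ and their division into equal parts}\label{sec:angles}

By an \emph{arc} we mean a germ at $0$ of a regular real analytic curve. It can be written as $\gamma=h(\R)$, where $h$ is a germ of holomorphic diffeomorphism of $(\C,0)$. Let $\sigma(z)=\bar z$. The Schwarz reflection in $\gamma$ is $\sigma_\gamma=h\circ\sigma\circ h^{-1}$. Conversely, every germ of antiholomorphic involution of $(\C,0)$ is the reflection in its set of fixed points, which is an arc. For a power series $g$, we write $\bar g=\sigma\circ g\circ\sigma$.

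\begin{definition}
Let $\theta\in\R$ and let $k\geq2$ be an integer.
\begin{enumerate}
\item An {\bf angle of magnitude $\theta$} is a pair of arcs $(\gamma_0,\gamma_1)$ whose tangent lines satisfy $T_0\gamma_1=e^{i\theta}T_0\gamma_0$.
\item A {\bf $k$-section} of this angle is a sequence of arcs $\beta_0=\gamma_0,\beta_1,\ldots,\beta_k=\gamma_1$ such that $(\beta_0,\beta_1)$ has magnitude $\theta/k$ and $\sigma_{\beta_j}(\beta_{j-1})=\beta_{j+1}$ for $0<j<k$. When $k=2$, the arc $\beta_1$ is a {\bf bisector}.
\end{enumerate}
\end{definition}

The two arcs determine $\theta$ only modulo $\pi$, and we regard $\theta$ as part of the data. Thus the interior and exterior bisectors correspond to $\theta$ and $\theta+\pi$.

These notions are conformally invariant, so we always take $\gamma_0=\R$. The \emph{germ of the angle} is $f=\sigma_{\gamma_1}\circ\sigma$. It is holomorphic, it satisfies $\bar f=f^{-1}$, and its multiplier is $\lambda=e^{2i\theta}$. If $\gamma_1=h(\R)$, then $f=h\circ\bar h^{-1}$.

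\begin{lemma}\label{lem:root}
The formula $g=\sigma_{\beta_1}\circ\sigma$ defines a bijection between the $k$-sections of the angle and the holomorphic germs $g$ such that
$$
g^k=f,\qquad g'(0)=e^{2i\theta/k},\qquad\bar g=g^{-1}.
$$
\end{lemma}

\begin{proof}
The condition $\bar g=g^{-1}$ means that $g\circ\sigma$ is an involution. It implies that all the maps $\tau_j=g^j\circ\sigma$ are involutions and that $\tau_j\circ\tau_{j-1}\circ\tau_j=\tau_{j+1}$. On the other hand, $\sigma_{\beta_j}(\beta_{j-1})=\beta_{j+1}$ is equivalent to $\sigma_{\beta_j}\circ\sigma_{\beta_{j-1}}\circ\sigma_{\beta_j}=\sigma_{\beta_{j+1}}$. So these conditions on the arcs hold if and only if $\sigma_{\beta_j}=\tau_j$ for all $j$. Then $\beta_k=\gamma_1$ reads $g^k=f$, and the condition on the magnitude of $(\beta_0,\beta_1)$ reads $g'(0)=e^{2i\theta/k}$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\theta\in\R$ and $k\geq2$. The following properties are equivalent.
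\begin{enumerate}
\item The number $\theta/\pi$ is a Brjuno number.
\item Every angle of magnitude $\theta$ is conformally equivalent to a pair of lines.
\item Every angle of magnitude $\theta$ has a $k$-section.
\end{enumerate}
\end{theorem}

The implication to be proved is $3\Rightarrow1$; the implications $1\Rightarrow2\Rightarrow3$ are classical. Set $\omega=e^{i\theta}$. Our counterexamples are the angles between $\R$ and the arcs of rational curves of degree at most three given by
\begin{equation}\label{eq:cubic}
t\longmapsto\omega\Big(t+s_1t^2+\frac{s_2t^3}{1-s_3t}\Big),\qquad(s_1,s_2,s_3)\in\C^2\times\R .
\end{equation}

\begin{theorem}\label{th:cubics}
Assume that $\theta/\pi$ is not a Brjuno number (it may be rational). For Lebesgue almost every $(s_1,s_2,s_3)$, the germ of the angle between $\R$ and the arc (\ref{eq:cubic}) has no holomorphic iterative root of any order $k\geq2$. In particular, this angle has no $k$-section for any $k\geq2$.
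\end{theorem}

We begin by complexifying the parameters. For $s\in\C^5$, let $|s|=\max_j|s_j|$ and
$$
p_s(z)=z+s_1z^2+\frac{s_2z^3}{1-s_3z},\qquad\tilde p_s(z)=z+s_4z^2+\frac{s_5z^3}{1-s_3z},
$$
$$
f_s(z)=\omega\,p_s\big(\tilde p_s^{\,-1}(\omega z)\big).
$$
The set $E=\{s_3\in\R,\ s_4=\bar s_1,\ s_5=\bar s_2\}$ is a real form of $\C^5$, which we identify with $\C^2\times\R$. For $s\in E$, the germ of the angle between $\R$ and the arc (\ref{eq:cubic}) is $f_s$. Outside $E$, we shall use the parameters $s=(1,\varepsilon,b,0,0)$, for which
\begin{equation}\label{eq:slice}
f_s(z)=P(z)+\varepsilon\,\frac{\omega^4z^3}{1-b\omega z},\qquad P(z):=\lambda z+\omega^3z^2 .
\end{equation}
The polynomial $P$ is conjugate to $\lambda z+z^2$ by a rotation.

Fix $k\geq2$ and $\mu\in\C$ with $\mu^k=\lambda$. For $m\geq2$, set
$$
d_m=\mu^{k-1}\sum_{j=0}^{k-1}\mu^{j(m-1)} .
$$
We say that $(k,\mu)$ is \emph{non-resonant} if no $d_m$ vanishes. Since $d_m=0$ implies $\lambda^{m-1}=1$, this is always the case when $\theta/\pi$ is irrational.

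\begin{lemma}\label{lem:formal}
If $(k,\mu)$ is non-resonant, every formal diffeomorphism with multiplier $\lambda$ has a unique formal $k$-th iterative root with multiplier $\mu$. The root of $f_s$ is
$$
g_s(z)=\mu z+\sum_{m\geq2}g_m(s)z^m,
$$
where $g_m$ is a polynomial of degree at most $m-1$.

If $(k,\mu)$ is resonant, then $f_s$ has no such formal root for almost every $s\in E$.
\end{lemma}

\begin{proof}
Give the weight $j-1$ to the coefficient of $z^j$ of a series with fixed multiplier. The coefficient of $z^m$ in a composition or in an inverse is then a homogeneous polynomial of weight $m-1$ in the coefficients of the given series. Write $f=\lambda z+\sum f_mz^m$ and $g=\mu z+\sum g_mz^m$. The equation $g^k=f$ reads
\begin{equation}\label{eq:recursion}
d_mg_m+\Pi_m(g_2,\ldots,g_{m-1})=f_m,\qquad m\geq2,
\end{equation}
where $\Pi_m$ is homogeneous of weight $m-1$. In particular, $\Pi_m$ has no constant or linear term.

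In the non-resonant case, (\ref{eq:recursion}) determines $g_m$ as a homogeneous polynomial of weight $m-1$ in $f_2,\ldots,f_m$. The coefficients of $z^j$ in $p_s$ and $\tilde p_s$ have degree at most $j-1$ in $s$. This gives the bound on the degree of $g_m(s)$.

In the resonant case, let $m$ be the least index with $d_m=0$. By (\ref{eq:recursion}), the existence of a root forces $f_m=\Pi(f_2,\ldots,f_{m-1})$, where the polynomial $\Pi$ has no constant or linear term. This relation does not hold for all $f_s$, $s\in\C^5$. If $m=2$, it fails for $P$. If $m\geq3$, take $s=(0,\varepsilon,1,0,0)$; then $f_m=\varepsilon\omega^{m+1}$ while $\Pi=O(\varepsilon^2)$. Finally, a non-zero polynomial on $\C^5$ vanishes only on a null subset of $E$.
\end{proof}

We recall Bernstein's inequality. A compact set $K\subset E$ of positive Lebesgue measure in $E$ is not pluripolar in $\C^5$, so its extremal function has logarithmic growth (see \cite[Chapter 5]{Kli91}). Hence there is $C_K\geq1$ such that
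\begin{equation}\label{eq:bernstein}
|\Pi(s)|\leq\big(C_K(1+|s|)\big)^d\max_K|\Pi|,\qquad s\in\C^5,
\end{equation}
for every polynomial $\Pi$ of degree at most $d$. As in \cite{PM01}, this will carry bounds on the roots from real to complex parameters. The next lemma turns such bounds into solutions of a twisted cohomological equation.

\begin{lemma}\label{lem:variation}
Let $(k,\mu)$ be non-resonant. Assume that, for some $M\geq1$,
\begin{equation}\label{eq:growth}
|g_m(s)|\leq\big(M(1+|s|)\big)^{m-1}\quad\text{for all }s\in\C^5,\ m\geq2 .
\end{equation}
Let $G$ be the $k$-th root of $P$ with multiplier $\mu$. Set $\zeta=e^{2\pi i/k}$ and $\kappa=2^{-k-4}$.
\begin{enumerate}
\item On $D_{\kappa/M}$, the map $G$ is holomorphic and injective, $|G(z)|\leq2|z|$, and $P'$ does not vanish.
\item There are germs $u_m\in\cO$, $m\geq3$, such that
\begin{equation}\label{eq:twisted}
u_m\circ G-\zeta G'u_m=\frac{\omega^4G'}{P'}\,z^m .
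\end{equation}
For every $\Lambda\geq1$, they are all holomorphic on $D_{\kappa/(M\Lambda)}$ and satisfy $\|u_m\|_{\kappa/(M\Lambda)}=O(\Lambda^{-m})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda\geq1$ and $r=1/(16M\Lambda)$. Take $s=(1,\varepsilon,b,0,0)$ with $\varepsilon,b\in D_\Lambda$. By (\ref{eq:growth}), we have $|g_m(s)|\leq(2M\Lambda)^{m-1}$. Hence $g_s(z)$ is holomorphic in $(\varepsilon,b,z)\in D_\Lambda\times D_\Lambda\times D_r$, and
$$
|g_s'(z)-\mu|\leq\sum_{m\geq2}m\,8^{1-m}<\frac12 .
$$
So $g_s$ is injective on $D_r$, where it satisfies $|g_s'|\geq1/2$ and $|g_s(z)|\leq2|z|$. For $\varepsilon=0$ we have $f_s=P$. By uniqueness, $g_s=G$ in that case, whatever the value of $b$. As $P'$ does not vanish on $D_{1/2}$, this proves the first point.

The function
$$
X(b,z)=\frac1{G'(z)}\,\frac{\partial g_s(z)}{\partial\varepsilon}\Big|_{\varepsilon=0}
$$
is holomorphic on $D_\Lambda\times D_r$. It is bounded there, by Cauchy's estimate. Let $T$ be the pull-back of vector fields by $G$, acting in the variable $z$. Thus $Tu=(u\circ G)/G'$ and $T^ju=(u\circ G^j)/(G^j)'$. We differentiate $g_s^k=f_s$ with respect to $\varepsilon$ at $\varepsilon=0$. By (\ref{eq:slice}),
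$$
\sum_{j=0}^{k-1}(G^{k-j})'\big(G^j(z)\big)\,X\big(b,G^j(z)\big)=\frac{\omega^4z^3}{1-b\omega z}.
$$
Dividing by $P'(z)=(G^{k-j})'(G^j(z))\,(G^j)'(z)$, we obtain
$$
(1+T+\cdots+T^{k-1})X=\frac{\omega^4}{P'(z)}\sum_{m\geq3}(b\omega)^{m-3}z^m .
$$
Write $1+T+\cdots+T^{k-1}=(T-\zeta)Q(T)$, where $Q$ is a polynomial of degree $k-2$. The function $Y=Q(T)X$ is holomorphic and bounded on $D_\Lambda\times D_{2^{-k}r}$, and $2^{-k}r=\kappa/(M\Lambda)$. We define the $u_m$ by the expansion
$$
Y(b,z)=\sum_{m\geq3}(b\omega)^{m-3}u_m(z).
$$
As germs, they do not depend on $\Lambda$. Cauchy's estimates in the variable $b$ give the stated bound. Comparing the powers of $b$, we find
\begin{equation}\label{eq:fields}
(T-\zeta)u_m=\omega^4z^m/P',
\end{equation}
which becomes (\ref{eq:twisted}) after multiplication by $G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cubics}]
There are countably many pairs $(k,\mu)$, and Lemma \ref{lem:formal} takes care of the resonant ones. Let $(k,\mu)$ be non-resonant. The set of $s\in E$ for which $g_s$ converges is the union of the compact sets
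$$
K_j=\{s\in E\;:\;|s|\leq j,\ |g_m(s)|\leq j^{m-1}\text{ for all }m\geq2\},\qquad j\geq1 .
$$
Assume that some $K_j$ has positive measure. Since $\deg g_m\leq m-1$, inequality (\ref{eq:bernstein}) gives (\ref{eq:growth}) with $M=jC_{K_j}$. By Lemma \ref{lem:variation}, the indifferent germ $G$ satisfies the assumptions of Corollary \ref{cor:germs}, with $a=\zeta G'$ and $e=\omega^4G'/P'$. Hence $G$ is linearizable, and so is $P=G^k$. This contradicts (B). The last assertion of the theorem follows from Lemma \ref{lem:root}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\theta/\pi$ be a Brjuno number, and let $f$ be the germ of an angle of magnitude $\theta$. By (A), there is a holomorphic germ $\varphi=z+O(z^2)$ such that $f(\varphi(z))=\varphi(\lambda z)$. It is unique, because $\lambda$ is not a root of unity. Since $\bar f=f^{-1}$ and $\bar\lambda=\lambda^{-1}$, the germ $\bar\varphi$ satisfies the same equation. Hence $\varphi$ commutes with $\sigma$, and $\varphi^{-1}\circ\sigma_{\gamma_1}\circ\varphi(z)=\lambda\bar z$. So $\varphi^{-1}$ maps both sides of the angle to lines. This proves $1\Rightarrow2$.

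A pair of lines has a $k$-section made of lines, whence $2\Rightarrow3$. Theorem \ref{th:cubics} gives $3\Rightarrow1$.
\end{proof}

\begin{remark}
Let $\psi=O(z^2)$ be any holomorphic germ. We may add $s_6\psi$ to $p_s$ and $s_6\bar\psi$ to $\tilde p_s$, where $s_6$ is one more real parameter. The proof of Theorem \ref{th:cubics} is unchanged, with $s_6=0$ in the special parameters used above. Now let $s_6$ be close to $1$ and the other parameters close to $0$. We see that, if $\theta/\pi$ is not a Brjuno number, every angle of magnitude $\theta$ is a limit of angles of the same magnitude that have no $k$-section for any $k\geq2$.
\end{remark}

\begin{example}\label{ex:divisors}
For the bisector, $\mu=e^{i\theta}$ and $|d_{m+1}|=|1+e^{im\theta}|$. Define the continued fraction of $x=\theta/2\pi$ inductively, by taking the partial quotient $a_{n+1}=1$ if $q_n$ is even and $a_{n+1}\geq\exp(q_n)$ if $q_n$ is odd. Infinitely many $q_n$ are odd, so neither $x$ nor $2x=\theta/\pi$ is a Brjuno number.

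Suppose that $|mx-j-\frac12|<1/(12m)$ for some integers $m\geq1$ and $j$. The reduced form $p/q$ of $(2j+1)/(2m)$ has an even denominator and satisfies $|x-p/q|<1/(3q^2)$. By Legendre's theorem, it is a convergent $p_n/q_n$. But $a_{n+1}=1$ gives $|x-p_n/q_n|>1/(3q_n^2)$, a contradiction. Therefore
$$
|1+e^{im\theta}|\geq\frac1{3m}\quad\text{for all }m\geq1 .
$$
Yet, by Theorem \ref{th:cubics}, the formal bisector diverges for almost every arc (\ref{eq:cubic}).
\end{example}

\begin{corollary}
Assume that $\theta/\pi$ is irrational and is not a Brjuno number. For every $n\geq1$, there is an angle of magnitude $\theta$ that has a $k$-section if and only if $k$ divides $n$.
\end{corollary}

\begin{proof}
The set of Brjuno numbers is invariant under multiplication by non-zero rationals. So Theorem \ref{th:cubics} provides an angle of magnitude $\theta/n$ whose germ $g$ has no holomorphic iterative root of order at least $2$. Then $f=g^n$ is the germ of an angle of magnitude $\theta$. If $k$ divides $n$, the germ $g^{n/k}$ defines a $k$-section.

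Conversely, let $h$ be a holomorphic germ with $h^k=f$ and $h'(0)=e^{2i\theta/k}$. Let $l$ be the least common multiple of $n$ and $k$, and write $1/l=x/n+y/k$ with integers $x,y$. The germ $g^x\circ h^y$ commutes with $f$ and has multiplier $e^{2i\theta/l}$. Since $\lambda$ is not a root of unity, a germ that commutes with $f$ is determined by its multiplier. Hence $(g^x\circ h^y)^{l/n}=g$, which forces $l=n$.
\end{proof}

We finally turn to the size of the bisector. Let $\theta/\pi$ be a Brjuno number. Every angle of magnitude $\theta$ then has a $k$-section, which is unique by Lemmas \ref{lem:root} and \ref{lem:formal}. Let $R_k(\theta)$ be the largest $R\leq1$ with the following property: for every arc (\ref{eq:cubic}) with $|s_1|,|s_2|,|s_3|\leq1$, the reflection $\sigma_{\beta_1}$ extends to an injective antiholomorphic map on $D_R$.

\begin{theorem}\label{th:size}
There is a constant $C$, depending only on $k$, such that for every Brjuno number $\alpha=\theta/\pi$,
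$$
-C\leq\log R_k(\theta)+B(\alpha)\leq C+\sqrt{6B(\alpha)} .
$$
\end{theorem}

\begin{proof}
Let $\mu=e^{2i\theta/k}$ and $K=\{s\in E:|s|\leq1\}$. For $s\in K$ we have $\sigma_{\beta_1}=g_s\circ\sigma$. By compactness, the maps $f_s$, $s\in K$, are holomorphic and injective on a disc $D_{r_0}$ that does not depend on $\theta$. By (A), each of them is conjugate to a rotation on a domain containing the disc of radius $r_0\exp(-B(\alpha)-C_0)$. By uniqueness of the root, $g_s$ is the rotation by $\mu$ of that domain. This proves the left inequality.

For the right inequality, write $R=R_k(\theta)$. If $s\in K$, Koebe's growth theorem gives $|g_s|\leq2R$ on $D_{R/2}$. Hence $|g_m(s)|\leq(8/R)^{m-1}$ for $m\geq2$. By (\ref{eq:bernstein}), the estimate (\ref{eq:growth}) holds with $M=8C_K/R$. We apply Lemma \ref{lem:variation} with $\Lambda=1$ and set
$$
R_1=\frac\kappa{3M}=\frac{\kappa R}{24C_K}.
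$$
The $u_m$ are uniformly bounded on $D_{3R_1}$. Together with $G$, they satisfy on $\overline{D_{R_1}}$ all the hypotheses of Proposition \ref{prop:key} that precede (\ref{eq:decay}).

Let $\Delta$ be the Siegel disc of $P$. Let $\varphi:D_\rho\to\Delta$ be the conformal map with $\varphi(0)=0$ and $\varphi'(0)=1$. By (C), it is enough to prove that
\begin{equation}\label{eq:goal}
\log R_1\leq\log(62\rho)+\sqrt{6\log^+(1/\rho)} .
\end{equation}
We may thus assume that $62\rho\leq R_1$.

We first estimate $u_m$ inside $\Delta$. Near the origin we have $G(\varphi(z))=\varphi(\mu z)$. Setting $\xi_m=(u_m\circ\varphi)/\varphi'$, we can write (\ref{eq:fields}) as
$$
\mu^{-1}\xi_m(\mu z)-\zeta\xi_m(z)=\frac{\omega^4\varphi(z)^m}{P'(\varphi(z))\,\varphi'(z)} .
$$
The derivative $P'$ has no zero in $\Delta$, and $|\varphi|\leq2\rho$ on $\overline{D_{\rho/2}}$ by the growth theorem. So the right hand side is $O((2\rho)^m)$ on that disc. The left hand side multiplies the $n$-th Taylor coefficient of $\xi_m$ by $\mu^{n-1}-\zeta$. These numbers are non-zero and satisfy $|\mu^{n-1}-\zeta|\geq|\lambda^{n-1}-1|/k$. Since $\alpha$ is a Brjuno number, their inverses grow subexponentially in $n$. It follows that $\|\xi_m\|_{\rho/4}=O((2\rho)^m)$. By the growth theorem again, $\varphi(D_{\rho/4})$ contains $D_{\rho/8}$. Therefore
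$$
\|u_m\|_{\rho/8}=O\big((2\rho)^m\big).
$$
The implied constants may depend on $\theta$, but they do not depend on $m$.

Let $\delta=31\rho\leq R_1/2$. Hadamard's three circles theorem, applied with the radii $\rho/8<\delta<R_1$, gives
$$
\|u_m\|_\delta=O\big((2\rho)^{(1-\tau)m}\big),\qquad\tau=\frac{\log248}{\log(8R_1/\rho)} .
$$
Suppose that $(2\rho)^{1-\tau}\leq R_1/2$. By Proposition \ref{prop:key}, the iterates of $G$, hence those of $P$, are then uniformly bounded on $D_{31\rho/30}$. So this disc lies in $\Delta$. This contradicts the Schwarz lemma, since $\Delta$ has conformal radius $\rho$.

Thus $(2\rho)^{1-\tau}>R_1/2$. In terms of $\ell=\log(R_1/4\rho)>0$, this gives
$$
\ell<\tau\log\frac1{2\rho}\leq\frac6\ell\log\frac1\rho ,
$$
where we have used $\log248<6$. Hence $\ell^2\leq6\log(1/\rho)$, which proves (\ref{eq:goal}).
\end{proof}

\begin{remark}
We do not know whether the term $\sqrt{6B(\alpha)}$ can be removed.
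\end{remark}

\end{document}
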